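# The sharp exponents in the $W^{2,\varepsilon}$ estimates for uniformly elliptic equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal exponent in the $W^{2,\varepsilon}$ estimate for supersolutions of uniformly elliptic equations, in every dimension $n$ and for every ellipticity ratio $K>1$. It is asymptotic to $n(n-1)^nK^{1-n}$, which proves a conjecture of Mooney. We also determine the optimal exponent in Lin's $W^{2,p}$ estimate for solutions of $a_{ij}u_{ij}=0$, for $n=3$ and all $K>4$, and for $n\ge4$ and all $K\ge20$. This answers a question of Le, Sun and Tran. The extremal examples are built by iterating periodic correctors with holes of critical size.

## 1. Introduction

Fix $n\ge2$ and $K>1$. A symmetric matrix $A$ is *admissible* if $I\le A\le KI$. Pucci's minimal operator is
$$\mathcal P(M)=\min_{A\text{ admissible}}\operatorname{tr}(AM)=\operatorname{tr}M^+-K\operatorname{tr}M^- .$$
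A *supersolution* is a continuous viscosity solution of $\mathcal P(D^2u)\le0$. For $x\in B_1$, let $\Theta_u(x)$ be the infimum of those $t\ge0$ for which some $\xi$ satisfies
$$u(y)\ge u(x)+\xi\cdot(y-x)-\tfrac t2|y-x|^2\qquad\text{for all }y\in B_1 .$$

Two basic estimates hold for small $p>0$. The first is due to Lin [Li]. For measurable admissible $A(x)$ and $u\in W^{2,n}(B_1)$,
$$\|D^2u\|_{L^p(B_{1/2})}\le C\big(\|u\|_{L^\infty(B_1)}+\|\operatorname{tr}(AD^2u)\|_{L^n(B_1)}\big).\tag{L$_p$}$$
The second is its one-sided version [CC, ASS]. For bounded supersolutions in $B_1$ and $t>0$,
$$\big|\{x\in B_{1/2}:\Theta_u(x)>t\|u\|_{L^\infty(B_1)}\}\big|\le Ct^{-p}.\tag{S$_p$}$$
In both, $C=C(n,K,p)$. We ask for the best $p$.

### Previous results

Armstrong, Silvestre and Smart [ASS] showed that (S$_p$) requires $p\le2/(K+1)$, and conjectured that this is sharp. Le [Le] proved (S$_p$) with $p\gtrsim K^{-1-n}$. Mooney [Mo] improved this to $p\gtrsim K^{1-n}$ and conjectured that the order $K^{1-n}$ is optimal in every dimension.

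Nascimento and Teixeira [NT1] proved the upper bound $p\le n/((n-1)K+1)$. In [NT2] they proved (S$_p$) for all $p$ below the number $\varepsilon(n,K)$ defined next. Their two bounds agree when $n=2$, and when $n=3$ and $K\le4$. For $n\ge3$ and large $K$ they leave a gap between the orders $K^{1-n}$ and $K^{-1}$.

For solutions in dimension three, the Cordes condition gives a $W^{2,2}$ estimate when $K<4$. Le, Sun and Tran [LST] showed that even the $W^{1,1}$ estimate fails when $K=2^{81}$. In their final remark they ask for the best exponent in Lin's estimate.

### Results

We identify vectors in $\mathbb R^n$ with diagonal matrices. We write $|M|$ for the operator norm and $\sigma_i(M)$ for the elementary symmetric functions of the eigenvalues. Set
$$X_j(s,S)=(\underbrace{S,\dots,S}_{j},\underbrace{-s,\dots,-s}_{n-j}),\qquad H_p(M,t)=\sum_{i=0}^n\sigma_i(M)\frac{t^{p-i}}{p-i}\quad(0<p<2,\ t>0).$$
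When $p=1$, read $t^{p-1}/(p-1)$ as $\log t$. For $1\le j\le n-1$ put
$$c_j=\frac{K(n-j)}j,\qquad Z_j=X_j(1,c_j),$$
so that $\mathcal P(Z_j)=0$. Define two exponents:

- $\varepsilon=\varepsilon(n,K)$ is the least $p\in(0,1)$ such that $H_p(Z_j,1)=0$ for some $j$. It exists by Lemma 3.1.
- $q=q(n,K)$ is the least $p\in(0,2)$ such that $H_p(Z_j,1)+H_p(-Z_j,c_j)=0$ for some $j$. If there is none, $q=2$.

**Theorem 1.** *Let $n\ge2$ and $K>1$.*

(a) *The estimate (S$_p$) holds at $p=\varepsilon$.*

(b) *There is a supersolution $u\in C(\overline{B_1})$ with $|\{x\in B_{1/2}:\Theta_u>t\}|\ge C^{-1}t^{-\varepsilon}$ for all $t\ge1$. In particular $\Theta_u\notin L^\varepsilon(B_{1/2})$.*

*Thus (S$_p$) holds if and only if $p\le\varepsilon(n,K)$.*

**Theorem 2.** *Let $n\ge3$ and $K>1$.*

(a) *The estimate (L$_p$) holds for all $p<q$.*

(b) *Suppose that $n=3$ and $K>4$, or that $n\ge4$ and $K\ge20$. Then $q<2$, and there are smooth admissible $A_m$ and smooth $u_m$ with*
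$$\operatorname{tr}(A_mD^2u_m)=0\ \text{ and }\ |u_m|\le1\ \text{ in }B_1,\qquad \|D^2u_m\|_{L^q(B_{1/2})}\to\infty .$$

*In these cases (L$_p$) holds if and only if $p<q(n,K)$.*

Theorem 1(a) is the endpoint case of the estimate in [NT2]. The main new results are Theorem 1(b) and both parts of Theorem 2.

**Corollary 3.**

(i) *As $K\to\infty$, we have $\varepsilon\sim n(n-1)^nK^{1-n}$, so Mooney's conjecture holds. For $n\ge3$ we also have $q\sim2n(n-1)^nK^{1-n}$.*

(ii) *For fixed $K$, the exponent $\varepsilon$ decays exponentially in the dimension:*
$$\lim_{n\to\infty}\varepsilon(n,K)^{-1/n}=\max_{0\le\kappa\le1}(1+(K-1)\kappa)K^{-\kappa}>1 .$$

(iii) *For $K>4$, $q(3,K)$ is the unique $p\in(0,2)$ with*
$$\int_1^{K/2}\Big(\frac K2-y\Big)\big(1+(3-p)y^{p-2}+(2-p)y^{p-3}\big)\,dy=\frac{2(3-p)}p .\tag{1.1}$$
*In particular, the $W^{2,1}$ estimate holds in dimension three if and only if $K<2c_*\approx5.346$, where $c_*>2$ solves $c^2-4c-5+(4c-2)\log c=0$.*

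For $n\ge4$ and $K<20$, we prove that $q$ is optimal only under the explicit condition of Proposition 6.1. We do not study exponents $p\ge2$ in the Cordes range.

### Method and credit

The examples resemble the corrector construction of Kim, Lee, Lee and Yoo [KLLY], which goes back to Cioranescu and Murat [CM]. One adds to a quadratic polynomial a periodic corrector that is singular on an array of small holes and has a constant right-hand side elsewhere. At the critical size the holes have negligible volume, but they shift the equation in the bulk by a finite amount. The example in [ASS] is a single array of this kind.

We use slab-shaped holes, and correct again both inside and outside them. When the Hessian has size $m$, the critical volume fraction is of order $1/m$. One eigenvalue changes sign in the holes, and its modulus grows by an amount of order one in the bulk. The number of positive eigenvalues then performs a random walk, and the survival probability of this walk gives the exponent.

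Iterated slab corrections are laminates in the sense of convex integration [MS, AFS, LST]. Chen, Trudinger and Wang [CTW] use a closely related birth-and-death laminate, and a function of the same form as $H_p$, for a different problem: the sharp Aleksandrov–Bakelman–Pucci exponent. Integrating the contact inequality over all openings is the idea of [NT2]. For solutions we need two further ingredients. One is a function coupling the upper and lower contact sets. The other is a walk steered so that it stops only at zeros of that function.

## 2. Iterated correctors

**Lemma 2.1.** *Let $U$ be bounded and open, $e$ a coordinate vector, $a,b>0$ and $0<\eta<1$. There are $w\in C_c^\infty(U)$ and disjoint open sets $U^\pm\subset U$ such that:*

- *$|w|\le\eta$, and $D^2w$ is everywhere within $\eta$ of the segment $[-a,b]\,e\otimes e$;*
- *$D^2w=b\,e\otimes e$ on $U^+$ and $D^2w=-a\,e\otimes e$ on $U^-$;*
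- *$|U^+|\ge(1-\eta)\frac a{a+b}|U|$ and $|U^-|\ge(1-\eta)\frac b{a+b}|U|$.*

*Proof.* Consider the periodic function equal to $b$ on the intervals of length $a/(a+b)$ centred at the integers, and to $-a$ elsewhere. It has mean zero. If $g$ is a fine mollification of it, there is therefore a smooth periodic corrector $W$ with $W''=g$.

Take $\chi\in C_c^\infty(U;[0,1])$ equal to $1$ on an open subset of nearly full measure, and put $w=\chi(x)\,\delta^2W(x\cdot e/\delta)$. Then
$$D^2w=\chi\,g(x\cdot e/\delta)\,e\otimes e+O(\delta).$$
All assertions follow for small $\delta$, the last by periodic averaging. ∎

A *splitting process* is a martingale $(Y_l)_{l\ge0}$ in $\mathbb R^n$, with $Y_0$ deterministic, of the following type. At each step, depending on the history, either the process stops and stays constant forever, or we choose a coordinate vector $e$ and numbers $a,b>0$. In the second case
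$$Y_{l+1}=\begin{cases}Y_l+be&\text{with probability }a/(a+b),\\ Y_l-ae&\text{with probability }b/(a+b).\end{cases}$$

Put
$$\mathcal O_1=\{M:\mathcal P(M)<0\},\qquad\mathcal O_2=\{M:\mathcal P(M)<0,\ \mathcal P(-M)<0\}.$$

**Lemma 2.2.** *Let $\mathcal O$ be $\mathcal O_1$ or $\mathcal O_2$, and let $(Y_l)$ be a splitting process with values in $\mathcal O$. There are $u_l\in C^\infty(\mathbb R^n)$, converging uniformly to some $u$, such that*
$$D^2u_l\in\mathcal O,\qquad |u_l-\tfrac12x\cdot Y_0x|\le1,\qquad\int_{B_{1/2}}|D^2u_l|^p\ge\tfrac12|B_{1/2}|\,\mathbb E|Y_l|^p\quad(p>0).$$
*Moreover, to each stopped history, of probability $\pi$ and final value $Y$, there corresponds an open subset of $B_{1/2}$ of measure at least $\frac\pi2|B_{1/2}|$ on which $u$ is smooth with $D^2u=Y$. These sets are pairwise disjoint.*

*Proof.* Since $\mathcal P$ is monotone, a segment parallel to $e\otimes e$ lies in $\mathcal O$ whenever its endpoints do.

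Start with $u_0=\frac12x\cdot Y_0x$ and the set $B_{1/2}$. Suppose the finitely many histories up to time $l$ have been assigned disjoint open sets on which $D^2u_l=Y_l$. On each set whose history splits, add the function from Lemma 2.1, and assign $U^\pm$ to the two continuations. Choose $\eta\le2^{-l-2}$ smaller than the distance from the splitting segment to the complement of $\mathcal O$. This defines $u_{l+1}$.

The conclusions follow from $\sum_l2^{-l-2}\le1$ and $\prod_l(1-2^{-l-2})\ge\frac12$. ∎

## 3. The function $H_p$

We write $H=H_p$ when $p$ is fixed. For $X\in\mathbb R^n$, the function $H(X,t)$ is symmetric in the entries of $X$ and affine in each of them. For $p\ne1$ it is homogeneous of degree $p$ in $(X,t)$. Termwise calculation gives
$$\partial_tH(M,t)=t^{p-1}\det(I+M/t),\tag{3.1}$$
$$\partial_{X_1}\partial_{X_2}H(X,t)=-\int_t^\infty z^{p-3}\prod_{i\ge3}(1+X_i/z)\,dz,\tag{3.2}$$
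$$H(M,t)=\frac{t^p}p-\int_t^\infty\big(\det(I+M/z)-1\big)z^{p-1}\,dz\qquad(p<1).\tag{3.3}$$
So on the region $M\ge-tI$, the function $H$ is nondecreasing in $t$, and the mixed derivative (3.2) is strictly negative.

For $1\le j\le n-1$ let $D_j(t)=(1-1/t)_+^{n-j}(1+c_j/t)^j$.

**Lemma 3.1.** *Each function $p\mapsto H_p(Z_j,1)$ has exactly one zero in $(0,1)$, is positive before it, and is negative after it. Moreover,*
$$\int_0^T(1-D_j(t))\,t^{\varepsilon-1}\,dt\ge0\qquad\text{for all }T>0\text{ and all }j.\tag{3.4}$$

*Proof.* By (3.3), $H_p(Z_j,1)=\int_0^\infty(1-D_j)t^{p-1}dt$.

As a function of $1/t\in[0,1)$, $\log D_j$ is strictly concave. It vanishes at $0$ with slope $(K-1)(n-j)>0$, and tends to $-\infty$ at $1$. Hence $1-D_j$ is positive on some interval $(0,t_j)$ and negative on $(t_j,\infty)$.

It follows that $t_j^{-p}H_p(Z_j,1)$ is strictly decreasing in $p\in(0,1)$. Its limits at $0$ and $1$ are $+\infty$ and $-\infty$. Finally, the integral in (3.4) first increases with $T$ and then decreases to $H_\varepsilon(Z_j,1)\ge0$. ∎

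## 4. Supersolutions

### Proof of Theorem 1(b)

Choose $r$ with $H_\varepsilon(Z_r,1)=0$. Put $c=c_r$ and $h_j=H_\varepsilon(X_j(1,c),1)$. By (3.3),
$$h_0>h_1>\dots>h_r=0 .$$

Apply Euler's identity to $H_\varepsilon$ at $(X_j(1,c),1)$, where $j<r$. The $t$-derivative vanishes by (3.1). The derivative in a positive entry is $(h_j-h_{j-1})/(1+c)$, and the derivative in a negative entry is $(h_{j+1}-h_j)/(1+c)$. Therefore
$$(n-j)(h_{j+1}-h_j)+jc\,(h_{j-1}-h_j)=-\varepsilon(1+c)h_j\qquad(0\le j<r),\tag{4.1}$$
where the second term is absent if $j=0$.

We define a splitting process in rounds, starting from $(-3,\dots,-3)$. At the start of round $m\ge1$, every entry lies in $\{-(m+2),\,cm\}$. During the round we split the $n$ entries, one after another, into the two values $-(m+3)$ and $c(m+1)$. We stop as soon as $r$ entries are positive.

Every state in round $m$ has at most $r$ positive entries, so
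$$\mathcal P(Y)\le rc(m+1)-K(n-r)(m+2)=-K(n-r)<0.$$
Thus the process takes values in $\mathcal O_1$.

Let $J_m$ be the number of positive entries at the start of round $m$, with $J_m=r$ if the process has stopped. Put $d_m=(1+c)m+c+3$. When it is split in round $m$, a negative entry changes sign with probability $1/d_m$, and a positive entry with probability $c/d_m$. Two or more sign changes in one round have probability $O(m^{-2})$. So (4.1) gives
$$\mathbb E[h_{J_{m+1}}\mid J_m=j]=h_j\Big(1-\frac\varepsilon m+O(m^{-2})\Big)\qquad(j<r).$$
For $j=r$ both sides vanish. Also $\mathbb Eh_{J_m}>0$ for every $m$, since with positive probability no sign has changed. Multiplying over the rounds gives
$$\mathbb P(J_m<r)\asymp\mathbb Eh_{J_m}\asymp m^{-\varepsilon}.$$
Hence the process stops almost surely. With probability at least $C^{-1}m^{-\varepsilon}$, its final value has an entry at most $-(m+2)$.

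Let $u$ be given by Lemma 2.2. It is a uniform limit of classical supersolutions, so it is a supersolution. On the open sets in that lemma, $\Theta_u\ge-\lambda_{\min}(D^2u)$. Thus $|\{\Theta_u\ge m+2\}\cap B_{1/2}|\ge C^{-1}m^{-\varepsilon}$ for all $m\ge1$. ∎

### Proof of Theorem 1(a)

For $w$ defined on $\mathbb R^n$, define $\theta_w$ like $\Theta_w$, but with $y$ ranging over $\mathbb R^n$.

**Lemma 4.1.** *If $w$ is semiconcave with compact support in $B_1$, then for all $t>0$,*
$$\int_{B_1\cap\{\theta_w\le t\}}\det(I+D^2w/t)\,dx\ge|B_1| .$$

*Proof.* Given $y\in B_1$, let $x$ minimize $w(x)+\frac t2|x-y|^2$ over $\mathbb R^n$. Then $\theta_w(x)\le t$, the function $w$ is differentiable at $x$, and $y=x+Dw(x)/t$. This forces $x\in B_1$.

At each point of $\{\theta_w\le t\}$, $w$ is touched from both sides by paraboloids of bounded opening. So $x\mapsto x+Dw(x)/t$ is Lipschitz on this set, with differential $I+D^2w/t\ge0$ almost everywhere. This step is standard; see [Mo, §3]. The area formula concludes the proof. ∎

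Normalize so that $1\le u\le2$. Let $g=4(1-|x|^2)$, and let $w=\min(u-g,0)$ in $B_1$, extended by zero. Then $w$ vanishes for $|x|\ge\sqrt3/2$. The function $v=w+g$ is a supersolution, with $v\le u$ in $B_1$ and $v=u$ in $B_{1/2}$. Hence
$$\Theta_u\le\theta:=\theta_w+8\qquad\text{in }B_{1/2}.$$
It suffices to show $|\{\theta>T\}\cap B_1|\le CT^{-\varepsilon}$.

We may assume that $w$ is semiconcave. Indeed, inf-convolutions of $u$ are semiconcave supersolutions in $B_{0.9}$, and the corresponding functions $w_k$ converge uniformly to $w$. Then $\theta_w\le\liminf\theta_{w_k}$, and Fatou's lemma applies.

Put
$$G(x,t)=1-\mathbf 1_{\{\theta(x)\le t\}}\det(I+D^2v(x)/t).$$
Then $G\le1$. For $t>8$ apply Lemma 4.1 with $t-8$ in place of $t$. This gives, for all $t>0$,
$$\int_{B_1}G(x,t)\,dx\le|B_1|\big(1-(1-8/t)_+^n\big)\le|B_1|\min(1,8n/t).\tag{4.2}$$

We claim that $\int_0^TG(x,t)t^{\varepsilon-1}dt\ge0$ for almost every $x$. Almost everywhere, $M=D^2v(x)$ satisfies $\mathcal P(M)\le0$ and $M\ge-\theta(x)I$. If $M\le0$, then $G\ge0$.

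Otherwise $M$ has $j$ positive eigenvalues with $1\le j\le n-1$. Let $-s$ be the mean of the other $n-j$ eigenvalues. Then $0<s\le\theta(x)$, and the mean of the positive ones is at most $c_js$. The arithmetic–geometric mean inequality, applied to each group, gives $G(x,t)\ge1-D_j(t/s)$. The claim now follows from (3.4).

Where $\theta(x)>T$, the same integral equals $T^\varepsilon/\varepsilon$. By (4.2), and since $0<\varepsilon<1$,
$$\frac{T^\varepsilon}\varepsilon\,|\{\theta>T\}\cap B_1|\le|B_1|\int_0^\infty\min(1,8n/t)\,t^{\varepsilon-1}dt=C .\qquad∎$$

## 5. The two-sided function

In this section and the next, $n\ge3$. Let
$$\mathcal C=\{M:\mathcal P(M)\le0,\ \mathcal P(-M)\le0\}.$$
This is the cone of matrices with $\operatorname{tr}(AM)=0$ for some admissible $A$. For $s,S>0$ and $0\le j\le n$ put
$$\Psi(M;s,S)=H(M,s)+H(-M,S),\qquad\Phi_j(s,S)=\Psi(X_j(s,S);s,S).$$
These functions are smooth, homogeneous of degree $p$, and continuous in $p\in(0,2)$, including at $p=1$. Also $\Phi_j(s,S)=\Phi_{n-j}(S,s)$.

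On the region $-sI\le M\le SI$, (3.1) and (3.2) show that
$$\Psi\text{ is nondecreasing in }s\text{ and in }S,\qquad\partial_{X_1}\partial_{X_2}\Psi<0.\tag{5.1}$$
Since $\Phi_j(1,c_j)\to+\infty$ as $p\to0$, we have $q>0$ and
$$\Phi_j(1,c_j)>0\qquad\text{for }p<q,\ 1\le j\le n-1.\tag{5.2}$$

**Lemma 5.1.**

(a) *For $1\le j\le n-1$,*
$$\partial_S\Phi_j=\frac{j(\Phi_j-\Phi_{j-1})}{s+S},\qquad\partial_s\Phi_j=\frac{(n-j)(\Phi_j-\Phi_{j+1})}{s+S}.$$

(b) *The sequence $\Phi_0,\dots,\Phi_n$ is strictly concave. For $2\le j\le n-1$, the function $\Phi_j$ is strictly concave in $S$.*

(c) *If $p<q$, $M\in\mathcal C$ and $-sI\le M\le SI$, then $\Psi(M;s,S)>0$.*

*Proof.* (a) By (3.1), $\partial_S\Psi=S^{p-1}\prod_i(1-X_i/S)$. This vanishes at $X_j(s,S)$, and so does $\partial_s\Psi$. Since $\Psi$ is affine in each entry, the derivatives in the entries are difference quotients, and the formulas follow.

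(b) Each second difference of the sequence equals $(s+S)^2\partial_{X_1}\partial_{X_2}\Psi$ at a point of $[-s,S]^n$, so it is negative. If $j\ge2$, then $\partial_{X_1}\partial_S\Psi$ also vanishes at $X_j(s,S)$. Hence
$$\partial_S^2\Phi_j=j(j-1)\,\partial_{X_1}\partial_{X_2}\Psi<0.\tag{5.3}$$

(c) For $1\le j\le n-1$, we have $X_j(s,S)\in\mathcal C$ exactly when $1/c_{n-j}\le S/s\le c_j$. By (5.2) and symmetry, $\Phi_j$ is positive at both ends of this range. By (b) it is positive throughout the range if $j\ge2$. The case $j=1$ follows from the case $j=n-1$ by symmetry.

The assertion is clear for $M=0$. Otherwise $M$ has $j$ positive eigenvalues with $1\le j\le n-1$. Let $S'$ be their mean, and let $-s'$ be the mean of the others. Then $X_j(s',S')\in\mathcal C$.

Replacing two eigenvalues by their mean preserves their sum and does not decrease their product. By (5.1), it does not increase $\Psi$. Averaging repeatedly within each group, and then using monotonicity, we get
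$$\Psi(M;s,S)\ge\Psi(X_j(s',S');s,S)\ge\Phi_j(s',S')>0 .\qquad∎$$

The construction in Section 6 needs to know where the first zero occurs.

**Lemma 5.2.** *Suppose that $n=3$ and $K>4$, or that $n\ge4$ and $K\ge20$. Then $q<2$. If $p=q$ and $\Phi_j(1,c_j)=0$, then $j>n/2$ and $c_j>1$.*

*Proof.* We have
$$\sigma_2(Z_{n-1})=K\Big(\frac{(n-2)K}{2(n-1)}-1\Big)>0.$$
So $\Phi_{n-1}(1,c_{n-1})\to-\infty$ as $p\uparrow2$, and $q<2$.

Let $p=q$, so that $\Phi_i(1,c_i)\ge0$ for $1\le i\le n-1$. Put $k=n-j$, $c=c_j$, $\psi_i=\Phi_i(1,c)$ and $\alpha=\psi_{j-1}$. Since $\psi_j=0$ and $jc=Kk$, Euler's identity and Lemma 5.1(a) give $\psi_{j+1}=-K\alpha$. Strict concavity then gives $\alpha>0$ and, for all indices in range,
$$\psi_{j-m}\le m\alpha,\qquad\psi_{j+m}\le-mK\alpha\qquad(m\ge0).\tag{5.4}$$

*Suppose that $j\le n/2$.* Then $j+1\le n-1$. We have $c_{j+1}=(1-\delta)c-\delta$, where
$$\delta=\frac\beta{j+1}\in(0,1),\qquad\beta=\frac{Kn}{j+Kk}.$$
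Let $N$ be binomial with parameters $j+1$ and $\delta$. Using (5.1), then the fact that $\Psi$ is affine in each entry, and then (5.4), we find
$$0\le\Phi_{j+1}(1,c_{j+1})\le\Psi(Z_{j+1};1,c)=\mathbb E\psi_{j+1-N}\le\alpha\big(\beta-1-(K-1)\mathbb P(N=0)\big).$$
Since $\beta-1=(K-1)j/(j+Kk)$, this says
$$\Big(1-\frac\beta{j+1}\Big)^{j+1}\le\frac j{j+Kk}.\tag{5.5}$$

If $j=1$, then $k\ge2$ and $\beta\le3K/(1+2K)$. So (5.5) gives $(K+2)^2\le4(1+2K)$, that is, $K\le4$. This is a contradiction.

If $j\ge2$, then $n\ge4$, $k\ge j$ and $\beta\le2K/(1+K)$. The quantity $(1-\beta/m)^m$ increases with $m>\beta$. So (5.5) gives $(K+3)^3\le27(K+1)^2$, which is false for $K\ge20$.

*Suppose that $c\le1$.* This is impossible when $n=3$ and $K>4$. So $K\ge20$, and $j\ge Kk\ge2$. Let $s'=c/c_{j-1}$. Then $-s'=-(1-\delta)+\delta c$, where now
$$\delta=\frac\beta{k+1},\qquad\beta=\frac n{j+Kk}<1.$$
With $N$ binomial with parameters $k+1$ and $\delta$, the same argument gives
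$$0\le\Phi_{j-1}(s',c)\le\mathbb E\psi_{j-1+N}\le\alpha\big(K(1-\beta)-(K-1)\mathbb P(N=0)\big).$$
Put $y=c/(1+c)\le\frac12$. Then $1-\beta=(1-1/K)y$, and so
$$y\ge\mathbb P(N=0)\ge(1-\beta/2)^2\ge\tfrac14(1+0.95\,y)^2 .$$
This fails for every $y\in[0,\frac12]$. ∎

## 6. Solutions

### Proof of Theorem 2(a)

By Hölder's inequality we may assume $p\ne1$. By approximation in $W^{2,n}$ we may assume that $u$ is smooth. Put $f=\operatorname{tr}(AD^2u)$ and normalize so that $\|u\|_\infty+\|f\|_{L^n}\le1$.

Take $\zeta\in C_c^\infty(B_1;[0,1])$ with $\zeta=1$ on $B_{1/2}$ and $|D\zeta|\le4$. Put
$$v=\zeta^2u,\qquad M=D^2v,\qquad a=\max(\theta_v,1),\qquad b=\max(\theta_{-v},1),\qquad\mu=\min(a,b).$$
The functions $a$ and $b$ are bounded, and $-aI\le M\le bI$.

*Step 1: an integral inequality.* Since $\int\operatorname{tr}M=0$, Lemma 4.1 gives, for $t\ge1$,
$$\int_{B_1}\Big(1+\frac{\operatorname{tr}M}t-\mathbf 1_{\{a\le t\}}\det(I+M/t)\Big)dx\le0 .$$
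Multiply by $t^{p-1}$ and integrate over $t\ge1$. The integral converges absolutely because $p<2$. For fixed $x$, the $t$-integral equals $H(M,a)-\frac1p-\frac{\operatorname{tr}M}{p-1}$. Adding the same inequality for $-v$, we obtain
$$\int_{B_1}\Psi(M;a,b)\,dx\le\frac2p|B_1|.\tag{6.1}$$

*Step 2: $M$ is close to $\mathcal C$.* We have $\zeta^2(D^2u-fI/\operatorname{tr}A)\in\mathcal C$ and $|M-\zeta^2D^2u|\le C(1+\zeta|Du|)$.

Let $0<\delta\le1$ and suppose $\zeta(x)>0$. On the ball of radius $\delta\zeta(x)$ about $x$ we have $|v|\le25\zeta(x)^2$. Evaluating the touching paraboloids on the boundary of this ball gives $|Dv|\le\zeta\,(26/\delta+\delta\mu)$ at $x$. Hence $\zeta|Du|\le C/\delta+\delta\mu$.

After renaming $\delta$, we conclude that for every $\delta\in(0,1]$,
$$\operatorname{dist}(M,\mathcal C)\le\delta\mu+F,\qquad F=C_\delta(1+|f|)\ge1.$$
Every $N\in\mathcal C$ satisfies $|N|\le nK\min(\lambda_{\max}(N),-\lambda_{\min}(N))$. Therefore $|M|\le C_0(\mu+F)$, with $C_0=C_0(n,K)\ge1$.

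*Step 3: a pointwise bound.* We claim that for a suitable $\delta=\delta(n,K,p)$,
$$\Psi(M;a,b)\ge C^{-1}|M|^p-CF^n.\tag{6.2}$$

Suppose first that $F\le\delta\mu$. Then $|M|\le2C_0\mu$ and $\operatorname{dist}(M,\mathcal C)\le2\delta\mu$. By (5.1), replacing $a$ and $b$ by their minima with $2C_0\mu$ does not increase $\Psi$. After division by $\mu$, the triple $(M,a,b)$ lies in the compact set
$$\{1\le a,b\le2C_0,\ -aI\le M\le bI\}.$$
By Lemma 5.1(c), $\Psi$ is positive on the part of this set where $M\in\mathcal C$. So for small $\delta$, compactness gives $\Psi\ge C^{-1}\mu^p$, and (6.2) follows.

Suppose next that $F>\delta\mu$. Then $|M|\le CF$. Since $a\ge1$ and $p<2$,
$$H(M,a)\ge a^p/p-CFa^{p-1}-CF^n\ge-CF^n,$$
where Young's inequality is used if $p>1$. The same bound holds for $H(-M,b)$. As $|M|^p\le CF^n$, (6.2) follows again.

Combining (6.1) and (6.2) gives $\int_{B_{1/2}}|D^2u|^p\le C$. ∎

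### Proof of Theorem 2(b)

By Lemma 5.2, it suffices to prove the following.

**Proposition 6.1.** *Let $0<p<2$. Suppose that $\Phi_r(1,c_r)=0$ for some $r$ with $n/2<r\le n-1$ and $c_r>1$. Then smooth solutions of $\operatorname{tr}(AD^2u)=0$, with $A$ smooth and admissible and $|u|\le1$ in $B_1$, can have arbitrarily large $\|D^2u\|_{L^p(B_{1/2})}$.*

*Proof.* Put $c=c_r$. By strict concavity there is $\rho\in(1,c)$ with $\Phi_r(1,\rho)\ne0$. Let $L$ be a large integer. All constants below are independent of $L$.

*Step 1: the process.* The states are vectors of nonzero integers. For a state $Y$, let $j$ be the number of positive entries, $S$ the smallest positive entry, and $s$ the smallest modulus of a negative entry. There are two moves:

- A *positive move* splits an entry equal to $S$ into the values $S+1$ and $-(s+1)$.
- A *negative move* splits an entry equal to $-s$ into the same two values.

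Start from $Y_0=X_r(L,\lfloor\rho L\rfloor)$ and use these rules:

- If $j=r$, stop if $S+3>cs$. Otherwise make a positive move.
- If $j=n-r$, stop if $s+3>cS$. Otherwise make a negative move.
- If $n-r<j<r$, make a positive move if $S\le s$, and a negative move otherwise.

A positive move leaves $s$ unchanged, raises $S$ by $0$ or $1$, and lowers $j$ by $0$ or $1$. It is made only when $S+3\le cs$; under the third rule this holds because $(c-1)s\ge(c-1)L\ge3$. The symmetric statements hold for negative moves.

By induction, every state has its entries in $\{S,S+1,-s,-s-1\}$ and satisfies
$$n-r\le j\le r,\qquad S+2\le cs,\qquad s+2\le cS.\tag{6.3}$$
Hence
$$\operatorname{tr}Y^+\le r(S+1)<rcs=K(n-r)s\le K\operatorname{tr}Y^-,$$
and symmetrically $\operatorname{tr}Y^-<K\operatorname{tr}Y^+$. So the process takes values in $\mathcal O_2$.

*Step 2: linear growth.* Let $\tau\le\infty$ be the stopping time. Let $\bar S$ and $-\bar s$ be the means of the positive and of the negative entries.

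A positive move without a sign change raises $\bar S$ by $1/j$. A positive move with a sign change raises $\bar S$ by an amount in $[0,1]$, and raises $\bar s$ by
$$\frac{s+1-\bar s}{n-j+1}\in[n^{-2},1].$$
Negative moves are symmetric. Together with (6.3), this gives
$$\bar s\asymp\bar S\asymp|Y_l|\asymp L+l\qquad\text{at all times }l\le\tau.$$

*Step 3: an approximate martingale.* Put $V(Y)=\Phi_j(\bar s,\bar S)$ and $R=L+l$. In a positive move at time $l$, the sign changes with probability
$$\frac1{s+S+2}=\frac1{\bar s+\bar S}+O(R^{-2}).$$
If it changes, $V$ becomes $\Phi_{j-1}(\bar s,\bar S)+O(R^{p-1})$. If not, $V$ becomes $\Phi_j(\bar s,\bar S+1/j)$. By Taylor's formula and Lemma 5.1(a), the conditional expectation of the increment of $V$ is
$$\frac1j\partial_S\Phi_j+\frac{\Phi_{j-1}-\Phi_j}{\bar s+\bar S}+O(R^{p-2})=O(R^{p-2}).\tag{6.4}$$
The same bound holds for negative moves.

At a stopped state, either $j=r$ and $\bar S=c\bar s+O(1)$, or $j=n-r$ and $\bar s=c\bar S+O(1)$. Since $\Phi_r(1,c)=\Phi_{n-r}(c,1)=0$, we get
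$$|V(Y_\tau)|\le C(L+\tau)^{p-1}.\tag{6.5}$$
On the other hand, $|V(Y_0)|\ge C^{-1}L^p$ by the choice of $\rho$.

*Step 4: large moments.* We claim that $\Sigma:=\sup_l\mathbb E|Y_l|^p\ge C^{-1}L^{p+1}$. We may assume $\Sigma<\infty$. Then $\mathbb E(L+\tau)^p\le C\Sigma$ by Step 2 and monotone convergence. So $\tau<\infty$ almost surely, and $\mathbb EV(Y_l)\to\mathbb EV(Y_\tau)$ by dominated convergence. From (6.4) and (6.5),
$$C^{-1}L^p\le\mathbb E(L+\tau)^{p-1}+\mathbb E\sum_{l<\tau}(L+l)^{p-2}\le\mathbb E(L+\tau)^p\Big(\frac1L+\sum_{l\ge0}\frac1{(L+l)^2}\Big)\le\frac{C\Sigma}L .$$
This proves the claim.

*Step 5: the solutions.* Apply Lemma 2.2, choose $l$ suitably, and divide $u_l$ by $CL$. We obtain a smooth $u$ with
$$|u|\le1\text{ in }B_1,\qquad D^2u\in\mathcal O_2,\qquad\int_{B_{1/2}}|D^2u|^p\ge C^{-1}L.$$
Near each point there are constant admissible $A_0,A_1$ with $\operatorname{tr}(A_0D^2u)<0<\operatorname{tr}(A_1D^2u)$. So, locally, a smooth convex combination of $A_0$ and $A_1$ annihilates $D^2u$. A partition of unity gives a smooth admissible $A$ with $\operatorname{tr}(AD^2u)=0$. Now let $L\to\infty$. ∎

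## 7. Proof of Corollary 3

Let $P_j(z)=(1-z)^{n-j}(1+c_jz)^j$. By (3.3),
$$pH_p(Z_j,1)=1-pI_j(p),\qquad I_j(p)=\int_0^1(P_j(z)-1)z^{-1-p}\,dz .$$

(i) The integral $I_j(p)$ is a polynomial of degree $j$ in $c_j$, with coefficients continuous in $p\in[0,\frac12]$. For $j=n-1$ and $p=0$, its leading coefficient is $1/(n(n-1))$. Also $c_{n-1}=K/(n-1)$.

Put $p=yK^{1-n}$ and let $K\to\infty$. Uniformly for bounded $y>0$,
$$pH_p(Z_j,1)\to\begin{cases}1,&j<n-1,\\ 1-y/(n(n-1)^n),&j=n-1,\end{cases}$$
while $pH_p(-Z_j,c_j)=c_j^p(1+O(p))\to1$. Both asymptotic formulas follow.

(ii) The maximum of $P_j$ on $[0,1]$ is attained where $1+c_jz=K(1-z)$. It equals $[(1+(K-1)\kappa)K^{-\kappa}]^n$ with $\kappa=(n-j)/n$. Let $\Delta$ be the largest of these maxima. Then $\Delta^{1/n}$ tends to the stated limit, which exceeds $1$ by strict convexity of $K^\kappa$.

Markov's inequality for polynomials gives $|P_j'|\le2n^2\Delta$ on $[0,1]$. Also $P_j\ge1-nz$. So for $p\le\frac12$ and large $n$,
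$$\frac{\Delta/2-1}{4n^2}-2n\le\max_jI_j(p)\le4n^2\Delta .$$
By Lemma 3.1, $1/(4n^2\Delta)\le\varepsilon\le16n^2/\Delta$ for large $n$.

(iii) By Lemma 5.2, $q$ is a zero of $p\mapsto\Phi_2(1,K/2)$. Direct calculation gives $\Phi_2(1,1)=4/(p(2-p))$. Since $\Phi_1(1,1)=\Phi_2(1,1)$, Lemma 5.1(a) gives $\partial_S\Phi_2(1,1)=0$. By (5.3) and (3.2),
$$\partial_S^2\Phi_2(1,y)=-\frac{2\big(1+(3-p)y^{p-2}+(2-p)y^{p-3}\big)}{(2-p)(3-p)} .$$
Taylor's formula now turns $\Phi_2(1,K/2)=0$ into (1.1).

Divide (1.1) by $3-p$. The right side becomes $2/p$, which decreases in $p$. The second factor of the integrand becomes $y^{p-2}+y^{p-3}+\int_1^yz^{p-4}dz$, which increases in $p$. So the root is unique and decreases strictly with $K$.

At $p=1$, with $c=K/2$, equation (1.1) reads $c^2-4c-5+(4c-2)\log c=0$. This gives the threshold for $K>4$. The case $K\le4$ follows because the admissible class grows with $K$. ∎

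## References

[AFS] K. Astala, D. Faraco, L. Székelyhidi Jr., Convex integration and the $L^p$ theory of elliptic equations, *Ann. Sc. Norm. Super. Pisa* 7 (2008).

[ASS] S. Armstrong, L. Silvestre, C. Smart, Partial regularity of solutions of fully nonlinear uniformly elliptic equations, *Comm. Pure Appl. Math.* 65 (2012), 1169–1184.

[CC] L. Caffarelli, X. Cabré, *Fully Nonlinear Elliptic Equations*, AMS, 1995.

[CM] D. Cioranescu, F. Murat, Un terme étrange venu d'ailleurs, *Collège de France Seminar* II, Pitman, 1982.

[CTW] S. Chen, N. S. Trudinger, X.-J. Wang, Sharp maximum estimates for linear uniformly elliptic equations with measurable coefficients, arXiv:2610.23596.

[KLLY] S. Kim, K.-A. Lee, S.-C. Lee, M. Yoo, Homogenization of an obstacle problem with highly oscillating coefficients and obstacles, arXiv:2410.09378.

[Le] N. Q. Le, Polynomial decay in $W^{2,\varepsilon}$ estimates for viscosity supersolutions of fully nonlinear elliptic equations, arXiv:1805.08135.

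[Li] F.-H. Lin, Second derivative $L^p$-estimates for elliptic equations of nondivergent type, *Proc. Amer. Math. Soc.* 96 (1986), 447–451.

[LST] N. Q. Le, Q. Sun, H. V. Tran, Unbounded variation solutions for uniformly elliptic equations in nondivergence form in dimension three, arXiv:2608.13380.

[Mo] C. Mooney, A proof of the Krylov–Safonov theorem without localization, arXiv:1811.04914.

[MS] S. Müller, V. Šverák, Convex integration for Lipschitz mappings and counterexamples to regularity, *Ann. of Math.* 157 (2003).

[NT1] T. M. Nascimento, E. V. Teixeira, New regularity estimates for fully nonlinear elliptic equations, arXiv:2204.06034.

[NT2] T. M. Nascimento, E. V. Teixeira, Sharp Hessian integrability for fully nonlinear elliptic supersolutions in low dimensions, arXiv:2609.06817.
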